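\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\A{\mathcal{A}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Small manifolds with no small minimal hypersurfaces]
{Small manifolds with no \\ small minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every closed connected manifold of dimension $n\geq 3$ carries Riemannian metrics of arbitrarily small volume and diameter in which every closed minimal hypersurface, smooth or singular, has area at least one. In particular, the least area of a minimal hypersurface cannot be estimated in terms of volume and diameter. On $\mathbb{S}^n$, for $n\geq 5$, the metrics can be taken to have positive scalar curvature.
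\end{abstract}

\maketitle

\section{Introduction}

Every closed Riemannian manifold contains a closed, possibly singular, minimal hypersurface \cite{Pitts, SS}, and it is natural to wonder how large the smallest one can be compared with the manifold itself. In two dimensions there is always a closed geodesic whose length is at most a multiple of the diameter, and one whose length is at most a multiple of the square root of the area; see \cite{CK}. In higher dimensions, motivated by a question of Gromov about closed geodesics \cite{Gromov}, Nabutovsky and Rotman \cite{NR1} proved the corresponding estimates for stationary one-dimensional cycles, with no assumption on the metric.

For hypersurfaces, the known estimates need more information. Those of Nabutovsky and Rotman \cite{NR2} involve homological filling functions as well as the volume or diameter. Glynn-Adey and Liokumovich \cite{GL} and Sabourau \cite{Sabourau} found a minimal hypersurface $\Sigma$ with
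\begin{equation}
\label{wanted}
\operatorname{Area}(\Sigma)\leq C(n)\Vol(M,g)^{\frac{n-1}{n}}
\end{equation}
when the Ricci curvature is nonnegative, and \cite{GL} gives the same inequality within any conformal class, with a constant depending on the class. The question of whether the volume estimate of \cite{NR1} extends to minimal surfaces in general is raised in \cite[Section 1.2]{GL}.

It is known that such an estimate cannot come from bounding the min-max width. Examples of Burago and Ivanov \cite{BI} lead to metrics of small volume and large width \cite{Guth}, and Papasoglu and Swenson \cite{PS} control the diameter as well; see also \cite{AM} for sweepouts of Berger spheres by two-spheres. However, a large width does not exclude other minimal hypersurfaces of small area. In a different direction, Fr\k{a}czyk and Lowe \cite{FL} showed that minimal submanifolds of codimension two in compact octonionic hyperbolic manifolds have volume at least proportional to the ambient volume. In those examples the dimension is sixteen and the topology varies.

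In this note we show that no estimate in terms of volume and diameter holds, on any manifold of dimension at least three. By a \emph{minimal hypersurface} we will mean a nonzero stationary integral $(n-1)$-varifold, and by its \emph{area} we mean its mass. This covers all closed immersed minimal hypersurfaces, and also the singular ones that can occur when $n\geq 8$. We write $\A(g)$ for the infimum of the areas of the minimal hypersurfaces of a metric $g$, and $\mathcal{R}(g)$ for its scalar curvature.

\begin{thm}
\label{main}
Suppose $M$ is a closed connected smooth manifold of dimension $n\geq 3$. Then $M$ carries smooth Riemannian metrics $g_i$ such that
$$\Vol(M,g_i)\to 0\qquad\text{and}\qquad \diam(M,g_i)\to 0$$
as $i\to\infty$, while $\A(g_i)\geq 1$ for every $i$.
\end{thm}

After rescaling we obtain metrics with volume and diameter at most one and with $\A$ as large as we like.

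Our construction resembles one that Lee and Topping \cite{LT}, following Lee, Naber and Neumayer \cite{LNN}, used to study limits of metrics of positive scalar curvature. They pull closed curves tight by means of a doubly warped metric on a surrounding tube. A path can then save distance by hopping between the shortened curves, although the lower bound on curvature survives. We will pull tight the circles in one layer of a tube and the transverse spheres in another. As in the work of Kazaras and Xu \cite{KX}, we stretch the remaining directions so that the areas of the coaxial cylinders are unaffected. Section \ref{block_sect} contains this construction.

The short circles have a second use, which is the main new point. Across a layer of short circles, the rotational symmetry of the tube can be switched off at negligible cost. This allows us to spin an arbitrary minimal hypersurface around the tube, and so to sweep out the middle of the tube by hypersurfaces of comparable area. On the other hand, the two tight layers force any such sweepout to be large. We carry this out in Section \ref{sweep_sect}, and in Section \ref{construct_sect} we squeeze the rest of the manifold into a region of small volume.

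In high dimensions we can also adapt the mechanism of \cite{LNN, LT}, in which the curvature of a small sphere pays for the shrinking. This shows that the hypothesis of nonnegative Ricci curvature in \eqref{wanted} cannot be replaced by positive scalar curvature.

\begin{thm}
\label{main_psc}
Suppose $n\geq 5$ and $M=\Sp^n$. Then the metrics in Theorem \ref{main} can be chosen to satisfy $\mathcal{R}(g_i)\geq i$.
\end{thm}

The extra arguments needed for Theorem \ref{main_psc} are in Section \ref{psc_sect}.

\begin{rem}
Theorem \ref{main_psc} fails in three dimensions, where $\mathcal{R}(g)\geq 6$ implies $\A(g)\leq 4\pi$ by a theorem of Song \cite{Song}.
\end{rem}

Our construction does not decide the following scale-invariant problem.

\begin{question}
Suppose $(M,g)$ is closed, of dimension three or four, with $\mathcal{R}(g)\geq 0$. Must it contain a minimal hypersurface satisfying \eqref{wanted}?
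\end{question}

\section{The building block}
\label{block_sect}

Fix $q\geq 1$ and $k\in\{0,2\}$, and set $n=q+k+2$. Let $(F,h_F)$ be a point if $k=0$ and the unit two-sphere if $k=2$. Only the case $k=0$ is needed for Theorem \ref{main}. Our tube is
$$U=\Sp^1\times D^{q+1},$$
where $D^{q+1}$ is the closed ball of radius $6$. We write $s\in\R/2\pi\mathbb{Z}$ for the coordinate on the circle and $r\in[0,6]$ for the radial coordinate on the ball. For $r>0$, the level sets of $r$ in $U\times F$ are copies of
$$L=\Sp^1\times\Sp^q\times F,$$
and we call them \emph{leaves}. Finally, set $b(r)=-(r^2-1)^2/225$. Then $b\leq 0$ everywhere, $b\geq -1$ on $[0,4]$, $b'>0$ on $(0,1)$, and $b'<0$ on $(1,\infty)$.

\begin{lma}
\label{block_lem}
Suppose $a\geq 1$ and $\e\in(0,1)$. Then for all sufficiently small $\eta>0$ there is a smooth metric
\begin{equation}
\label{ansatz}
g_\eta=\e^2dr^2+f_1(r)^2ds^2+f_2(r)^2h_{\Sp^q}+\eta^2h_F
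\end{equation}
on $U\times F$ with the following properties.
\begin{enumerate}
\item
For $r\geq 5$ we have $f_1=ae^b$ and $f_2=a$.
\item
The area density $\alpha=f_1f_2^q\eta^k$ of the leaves satisfies $\alpha'>0$ on $(0,1)$ and $\alpha'<0$ on $(1,6]$. On $[1,4]$ it equals $a^{q+1}e^b$.
\item
We have $f_2=a\eta$ on $[1,2]$, and $f_1\leq a\eta^n$ on $[3,4]$. Throughout $[0,4]$ we have $f_1\leq a\eta^{2-n}$.
\item
The volume is at most $C(n)a^{q+1}\e$ and the diameter is at most $11\e$.
\item
The sectional curvatures are at least $-C|\log\eta|^2$, where $C$ is independent of $\eta$.
\end{enumerate}
\end{lma}

Thus the spheres are pulled tight in one layer and the circles in another. The areas of the leaves do not notice, and the price in curvature is only logarithmic.

\begin{proof}
Fix a smooth concave function $\chi:[0,\infty)\to[0,1]$ with $\chi(x)=\sin x$ for small $x$ and $\chi(x)=1$ for $x\geq 2$. By concavity, there is $c_1>0$ such that for all $x>0$,
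\begin{equation}
\label{chi}
0\leq x\chi'(x)\leq\chi(x)\qquad\text{and}\qquad \frac{1-\chi'(x)^2}{\chi(x)^2}\geq c_1 .
\end{equation}
Next, choose smooth functions $\beta$ and $\vartheta$ on $[0,6]$, independent of $\eta$, as in Table \ref{zones}. Define $\gamma$ by
$$\beta+q\gamma+k=\vartheta.$$
Then $\gamma\equiv 1$ in zone 1 and $\gamma\equiv 0$ in zone 5.

\begin{table}[ht]
\caption{The exponents in the five zones}
\centering
\begin{tabular}{c || c c c c c}
\hline\hline
 & Zone 1 & Zone 2 & Zone 3 & Zone 4 & Zone 5\\
\hline
$r$ & $[0,2]$ & $[2,3]$ & $[3,4]$ & $[4,5]$ & $[5,6]$\\ [1ex]
$\beta$ & $2-n$ & nondecreasing & $n$ & nonincreasing & $0$\\ [1ex]
$\vartheta$ & $0$ & $0$ & $0$ & nondecreasing & $k$\\ [1ex]
\hline
\end{tabular}
\label{zones}
\end{table}

For $\eta<\e/(10a)$ we set
$$f_1=ae^{b(r)}\eta^{\beta(r)},\qquad f_2=a\eta^{\gamma(r)}\chi\Big(\frac{\e r}{a\eta}\Big).$$
The factor involving $\chi$ equals $1$ for $r\geq\frac12$. In terms of the arclength $t=\e r$, near $t=0$ the function $f_1$ is even and $f_2=a\eta\sin(t/(a\eta))$. Hence $g_\eta$ is smooth across $\{r=0\}$.

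Parts (1) and (3) can be read off from the table, and Part (2) follows from the formula
$$\alpha=a^{q+1}e^{b}\eta^{\vartheta}\chi\Big(\frac{\e r}{a\eta}\Big)^q.$$
In particular $\alpha\leq a^{q+1}$, which gives the volume bound. To join two given points, travel radially from the first to $\{r=1\}$ and correct the $\Sp^q$ and $F$ coordinates there. Continue radially to $\{r=3\}$, correct the coordinate $s$, and then travel radially to the second point. This path has length at most $10\e+3\pi a\eta\leq 11\e$, proving Part (4).

The curvature operator of the metric on $U$ is diagonal, with eigenvalues among
\begin{equation}
\label{curv}
-\frac{\ddot f_1}{f_1},\qquad -\frac{\ddot f_2}{f_2},\qquad -\frac{\dot f_1\dot f_2}{f_1f_2},\qquad \frac{1-\dot f_2^2}{f_2^2},
\end{equation}
where a dot denotes $d/dt$. For $r\geq\frac12$, the first two derivatives of $\log f_1$ and $\log f_2$ are bounded by $C|\log\eta|$, so each of these quantities is at least $-C|\log\eta|^2$. For $r\leq\frac12$, the function $f_1$ is a constant multiple of $e^b$, so $|\ddot f_1|\leq Cf_1$ and $|\dot f_1|\leq Ctf_1$. By \eqref{chi} and the concavity of $\chi$, the first and third quantities are then bounded and the other two are nonnegative. Taking the product with $F$ preserves the lower bound, and Part (5) follows.
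\end{proof}

\section{Minimal hypersurfaces that meet the building block}
\label{sweep_sect}

The aim of this section is the following lower bound, which requires very little of the manifold outside the tube.

\begin{lma}
\label{cross_lem}
There exists $c(n)>0$ with the following property. Fix $a$ and $\e$, and suppose that for all small $\eta$ the metric $g_\eta$ of Lemma \ref{block_lem} has been extended to a closed connected $n$-manifold $M\supset U\times F$ so that
$$\Ric(g_\eta)\geq -C|\log\eta|^2\qquad\text{and}\qquad \Vol(M,g_\eta)\leq C,$$
with $C$ independent of $\eta$. Then for all sufficiently small $\eta$, every minimal hypersurface in $(M,g_\eta)$ whose support meets the leaf $\{r=1\}$ has area at least $c(n)$.
\end{lma}

Given a minimal hypersurface $V$, we write $|V|$ for its area, $K$ for its support, and $d=\dist(\cdot,K)$. Stationarity means that
$$\int\Div_PX\,dV=0$$
for every smooth vector field $X$, where $\Div_PX$ is the trace of $\frac12\mathcal{L}_Xg$ over the tangent hyperplane $P$. By the monotonicity formula \cite[\S 17]{Simon}, $V$ has area at least $\rho^{n-1}/C(n)$ in any ball of radius $\rho$ centred on $K$, provided $\rho$ is below a threshold depending only on the local ambient geometry.

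We need two standard facts, and include their proofs. The first is the maximum principle (see \cite{White}). The second is a version of Frankel's second variation argument \cite{Frankel}.

\begin{lma}
\label{max_lem}
Suppose $f$ is smooth near $p\in K$, with $\nabla f(p)\neq 0$, and $f|_K$ has a local maximum at $p$. Then the trace of $\Hess f(p)$ over $\nabla f(p)^\perp$ is nonpositive.
\end{lma}

\begin{proof}
Suppose the trace is positive. Normalise so that $f(p)=0$ and $\nu=\nabla f(p)$ is a unit vector, and set $\tilde f=f+\frac{\lambda}{2}f^2-\dist(p,\cdot)^4$. For a unit vector $e$, the trace of $\Hess\tilde f(p)$ over $e^\perp$ is
$$\tr_{e^\perp}\Hess f(p)+\lambda\big(1-\langle e,\nu\rangle^2\big).$$
The first term is positive for $e$ near $\pm\nu$, so the sum is positive for all $e$ once $\lambda$ is large. Choose a small closed ball $B$ about $p$ on which $\Hess\tilde f$ has positive trace over every hyperplane, and such that $\tilde f<0$ on $K\cap B\setminus\{p\}$. Pick $\delta>0$ so that $\tilde f<-\delta$ on the part of $K\cap B$ outside the open concentric ball $B'$ of half the radius.

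Let $\omega$ be a smooth nondecreasing function vanishing precisely on $(-\infty,-\delta]$, and let $X$ be the product of $\omega(\tilde f)\nabla\tilde f$ with a cut-off function that is supported in $B$ and equal to $1$ on $B'$. Then $X$ vanishes near $K\setminus B'$, while in $B'$ we have
$$\Div_PX=\omega'(\tilde f)|\nabla^P\tilde f|^2+\omega(\tilde f)\tr_P\Hess\tilde f\geq 0,$$
with strict inequality near $p$. This contradicts stationarity.
\end{proof}

We say that a smooth function $\psi$ \emph{touches} a function $u$ \emph{from below} at $x$ if $\psi\leq u$ near $x$, with equality at $x$.

\begin{lma}
\label{dist_lem}
Suppose $\Ric\geq-\Lambda$, where $\Lambda\geq 0$, and $\psi$ touches $d$ from below at a point $x\notin K$. Then $|\nabla\psi(x)|=1$ and $\Delta\psi(x)\leq\Lambda d(x)$.
\end{lma}

\begin{proof}
Write $D=d(x)$, and let $\sigma$ be a unit-speed geodesic with $\sigma(0)=p\in K$ and $\sigma(D)=x$. We have $\psi(\sigma(t))\leq t$ for $t$ near $D$, with equality at $t=D$. Hence $\langle\nabla\psi,\sigma'\rangle=1$ and $\Hess\psi(\sigma',\sigma')\leq 0$ at $x$. Because $d$ is $1$-Lipschitz we also have $|\nabla\psi(x)|\leq 1$, so $\nabla\psi(x)=\sigma'(D)$.

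For small $v\in T_pM$, let $E_v$ be its parallel extension along $\sigma$, and let $l(v)$ be the length of the curve $t\mapsto\exp_{\sigma(t)}E_v(t)$, $t\in[0,D]$. The smooth function
$$f(\exp_pv)=\psi\big(\exp_xE_v(D)\big)-l(v)$$
vanishes at $p$ and is nonpositive on $K$. The first variation of $l$ vanishes, so $\nabla f(p)=\sigma'(0)$. Lemma \ref{max_lem} and the second variation formula give
$$\tr_{\sigma'(D)^\perp}\Hess\psi(x)+\int_0^D\Ric(\sigma',\sigma')\,dt\leq 0.$$
Adding the inequality $\Hess\psi(\sigma',\sigma')\leq0$ completes the proof.
\end{proof}

Recall that $d$ is locally semiconcave on $M\setminus K$. By Alexandrov's theorem, a locally semiconcave function $u$ is twice differentiable almost everywhere, and the singular part of its distributional Hessian is nonpositive. Consequently, if every $\psi$ touching $u$ from below at a point of an open set $\Omega$ satisfies $\Delta\psi\leq\kappa$ at that point, then
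\begin{equation}
\label{weak}
-\int\langle\nabla u,\nabla\varphi\rangle\leq\kappa\int\varphi
\end{equation}
for every Lipschitz $\varphi\geq0$ with compact support in $\Omega$. Similarly, bounds on $|\nabla\psi|$ at the points of contact give the same bounds on $|\nabla u|$ almost everywhere.

\begin{proof}[Proof of Lemma \ref{cross_lem}]
We may assume that $|V|\leq 1$. In this proof, $C(n)$ depends only on $n$, while $C$ may also depend on $a$, $\e$ and the constant in the hypothesis. Terms $o(1)$ tend to zero as $\eta\to0$, uniformly in $V$ and in the parameter $\tau$ below. Set
$$\ell=\sqrt\eta.$$
For $\lambda>0$, let $\Phi_\lambda:\R\to[0,1]$ be the continuous function that equals $1$ on $(-\infty,\lambda]$, equals $0$ on $[2\lambda,\infty)$, and is affine in between. As a substitute for the area of a level set of a function $u$ we use
$$m_\lambda(u)=\lambda^{-1}\Vol\{\lambda<u<2\lambda\}.$$

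\medskip
\noindent\emph{Step 1: The level sets of $d$.}
For small $\rho$, take a maximal disjoint family of balls of radius $\rho$ centred on $K$. By monotonicity it has at most $C(n)|V|\rho^{1-n}$ members, and the concentric balls of radius $4\rho$ cover $\{d<2\rho\}$. Thus $K$ has zero volume and $\limsup_{\rho\to0}m_\rho(d)\leq C(n)|V|$.

By Lemma \ref{dist_lem}, we can apply \eqref{weak} to $d$ on $\{0<d<3\ell\}$, with $\kappa=C\ell|\log\eta|^2=o(1)$. Given $\lambda\leq\ell$ and $\rho<\lambda/2$, the test function $\Phi_\lambda(d)-\Phi_\rho(d)$ yields $m_\lambda(d)-m_\rho(d)\leq\kappa\Vol(M)$. Letting $\rho\to 0$ with $\eta$ fixed, we find that
\begin{equation}
\label{start}
m_\lambda(d)\leq C(n)|V|+o(1)\qquad\text{uniformly for }\lambda\in(0,\ell].
\end{equation}
The level sets of $d$ have zero volume, so summing over $\lambda=2^{-j}\ell$ also gives
\begin{equation}
\label{nbhd}
\Vol\{d<2\ell\}\leq C\ell.
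\end{equation}

\medskip
\noindent\emph{Step 2: Spinning around the tube.}
Let $R_\sigma$ be the isometry $s\mapsto s+\sigma$ of $U\times F$. Let $\zeta(r)$ be $4a\eta^n$ times a fixed smooth function with values in $[0,1]$ that vanishes for $r\leq 3$ and equals $1$ for $r\geq\frac72$. On $[3,4]$ we have $\Delta\zeta=\e^{-2}(\zeta''+b'\zeta')$ by Part (2) of Lemma \ref{block_lem}, so
$$|\nabla\zeta|+|\Delta\zeta|\leq C\eta^n.$$
For $\tau\in[0,\pi]$, define on $\{r<4\}$ the function
$$u_\tau=\min\Big\{d,\ \zeta+\min_{|\sigma|\leq\tau}d\circ R_\sigma\Big\}.$$
Where $\frac72\leq r<4$, the circles are so short that $d\circ R_\sigma\geq d-\pi a\eta^n$, and hence $u_\tau=d$. We can therefore extend $u_\tau$ to a Lipschitz function on $M$ by setting it equal to $d$ elsewhere. We have $u_0=d$, and by Part (3) of Lemma \ref{block_lem},
\begin{equation}
\label{speed}
0\leq u_\tau-u_{\tau'}\leq a\eta^{2-n}(\tau'-\tau)\qquad\text{for }\tau\leq\tau'.
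\end{equation}

Consider the open set $\Omega_\tau=\{\ell/2<u_\tau<3\ell\}$. For small $\eta$ we have $\zeta<\ell/4$, so on $\Omega_\tau$ all the distances in the definition of $u_\tau$ exceed $\ell/4$. Hence $u_\tau$ is locally semiconcave there. If $\psi$ touches $u_\tau$ from below at $x\in\Omega_\tau$, then either $\psi$ touches $d$ from below at $x$, or $(\psi-\zeta)\circ R_{-\sigma}$ touches $d$ from below at $R_\sigma x$ for some $\sigma$. In both cases $0<d<3\ell$ at the point of contact. By Lemma \ref{dist_lem}, inequality \eqref{weak} holds for $u_\tau$ on $\Omega_\tau$ with
$$\kappa=C\ell|\log\eta|^2+C\eta^n=o(1),$$
and moreover
\begin{equation}
\label{eikonal}
\big||\nabla u_\tau|-1\big|\leq C\eta^n\qquad\text{almost everywhere in }\Omega_\tau.
\end{equation}

\medskip
\noindent\emph{Step 3: The level sets stay small as they spin.}
Suppose that $0\leq\tau'-\tau\leq\ell\eta^{n-2}/(4a)$, and abbreviate $u=u_\tau$ and $\tilde u=u_{\tau'}$. By \eqref{speed} we have $u-\ell/4\leq\tilde u\leq u$. Thus
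$$\varphi=\Phi_\ell(\tilde u)-\Phi_\ell(u)$$
is nonnegative and is supported in $\{3\ell/4\leq\tilde u\leq2\ell\}\subset\Omega_{\tau'}$. Applying \eqref{weak} to $\tilde u$ gives
$$\frac1\ell\int_{\{\ell<\tilde u<2\ell\}}|\nabla\tilde u|^2\leq\frac1\ell\int_{\{\ell<u<2\ell\}}\langle\nabla\tilde u,\nabla u\rangle+\kappa\int\varphi.$$
The set $\{\ell<u<2\ell\}$ lies in $\Omega_\tau\cap\Omega_{\tau'}$, so \eqref{eikonal} turns this into
$$m_\ell(\tilde u)\leq(1+C\eta^n)\Big(m_\ell(u)+\kappa\int\varphi\Big).$$
Any $\tau\in[0,\pi]$ can be reached from $0$ in at most $C\eta^{3/2-n}$ such steps. The product of the factors $1+C\eta^n$ is then at most $\exp(C\eta^{3/2})\leq 2$. The test functions telescope, so their sum is at most $1$. Together with \eqref{start}, this proves that
\begin{equation}
\label{small}
m_\ell(u_\tau)\leq 2m_\ell(d)+2\kappa\Vol(M)\leq C(n)|V|+o(1)
\end{equation}
for all $\tau\in[0,\pi]$.

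\medskip
\noindent\emph{Step 4: Comparing the two tight layers.}
Fix $\tau$, set $w=\Phi_\ell(u_\tau)$, and write $w_r:L\to[0,1]$ for the restriction of $w$ to a leaf. Let $\mu$ be the standard product probability measure on $L$, and define
$$v(\tau)=\int_Lw_1\,d\mu.$$
By \eqref{eikonal}, we have $|\nabla w|\leq 2/\ell$ and $\int|\nabla w|\leq 2m_\ell(u_\tau)$. For $1\leq r\leq4$ the volume element is at least $\e\,dr\,d\mu/C(n)$, while $|\partial_rw|\leq\e|\nabla w|$. Therefore \eqref{small} implies
\begin{equation}
\label{leaves}
\int_L|w_r-w_{r'}|\,d\mu\leq E\qquad\text{for all }r,r'\in[1,4],
\end{equation}
where $E=C(n)|V|+o(1)$ does not depend on $\tau$.

The set $\{0<w<1\}$ has volume $\ell\, m_\ell(u_\tau)\leq C\ell$. We can therefore pick $r_*\in[1,2]$ with $\mu\{0<w_{r_*}<1\}\leq C\ell$. Using \eqref{leaves} twice, we obtain
\begin{equation}
\label{lower}
\int_Lw_{r_*}w_3\,d\mu\geq\int_Lw_{r_*}^2\,d\mu-E\geq v(\tau)-2E-o(1).
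\end{equation}
On the leaf $\{r=r_*\}$ the factor $\Sp^q\times F$ has diameter at most $C\eta$. Since $|\nabla w|\leq2/\ell$, the function $w_{r_*}$ is uniformly within $C\eta/\ell=o(1)$ of a function of $s$ alone. On the leaf $\{r=3\}$ it is the circles that are short, and $w_3$ is uniformly within $o(1)$ of a function independent of $s$. By Fubini's theorem and \eqref{leaves},
$$\int_Lw_{r_*}w_3\,d\mu=\int_Lw_{r_*}\,d\mu\int_Lw_3\,d\mu+o(1)\leq v(\tau)^2+2E+o(1).$$
Comparing with \eqref{lower}, we conclude that
\begin{equation}
\label{gap}
v(\tau)\big(1-v(\tau)\big)\leq 4E+o(1).
\end{equation}

It remains to examine the ends of the family. When $\tau=0$, estimate \eqref{nbhd} provides $r\in[1,2]$ with $\int w_r\,d\mu\leq C\ell$, so $v(0)\leq E+o(1)$. For $\tau=\pi$ we use the hypothesis that $K$ contains a point $p$ of the leaf $\{r=1\}$. Any point of this leaf can be rotated to have the same coordinate $s$ as $p$, and it is then within a distance $C\eta<\ell$ of $p$. Hence $u_\pi<\ell$ on the whole leaf, and $v(\pi)=1$.

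By \eqref{speed}, $v$ is continuous. Thus either $v(0)>\frac12$, or $v(\tau)=\frac12$ for some $\tau$ and \eqref{gap} applies. In both cases $E\geq\frac1{16}-o(1)$, which for small $\eta$ bounds $|V|$ from below in terms of $n$ alone.
\end{proof}

\section{Construction of the collapsing metrics}
\label{construct_sect}

We now need a suitable metric on the complement of the tube. We call a boundary \emph{strictly mean convex} if the divergence $H$ of its outward unit normal $\nu$ along the boundary is positive. Handles of index at most $n-2$ are compatible with mean convexity, as in the work of Lawson and Michelsohn \cite{LM}. Those of index $n-1$ will be made into wide thin plates.

Recall that in dimension $n$, replacing a metric $g$ by $e^{2\psi}g$ has the effect
\begin{equation}
\label{conf}
\begin{aligned}
\Div_PX&\ \longmapsto\ \Div_PX+(n-1)X\psi,\\
H&\ \longmapsto\ e^{-\psi}\big(H+(n-1)\partial_\nu\psi\big).
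\end{aligned}
\end{equation}

\begin{lma}
\label{outer_lem}
Suppose $W$ is a compact connected manifold of dimension $n\geq3$ with nonempty boundary. Then there exists $c_0>0$ such that for every $\delta>0$ there is a metric on $W$ with the following properties.
\begin{enumerate}
\item
The volume is at most $\delta$, and every point lies within a distance $\delta$ of $\partial W$.
\item
The boundary is strictly mean convex.
\item
Every minimal hypersurface with compact support in the interior of $W$ has area at least $c_0$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose a Morse function $f:W\to(-\infty,1]$ with $\partial W=f^{-1}(1)$ as a regular level set. By \cite[Theorems 4.8 and 8.1]{Milnor}, we may assume that there are no critical points of index $n$, that those of index $n-1$ lie in $\{f=0\}$, and that the others lie in $\{f<0\}$. We call the critical points of index $n-1$ \emph{exceptional}.

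For some $\rho\in(0,1)$ there are disjoint Morse charts $B_{5\rho}\subset\R^j\times\R^{n-j}$ about the critical points, in which $f$ is a constant plus $|y|^2-|x|^2$. Here $j$ is the index, and $B_R$ denotes the closed coordinate ball of radius $R$. Choose a metric $\hat g$ that is Euclidean in these charts. Choose also a vector field $X$ with $Xf>0$ away from the critical points, and with
$$X=-x\cdot\partial_x+n\,y\cdot\partial_y$$
in the charts. If $j\leq n-2$, then in the corresponding chart every hyperplane $P$ satisfies
$$\Div_PX\geq-j+n(n-j-1)>0.$$
By \eqref{conf} and compactness, we can fix $\lambda\geq1$ so that for $g_0=e^{2\lambda f}\hat g$,
\begin{equation}
\label{expand}
\Div_PX>0\quad\text{for all $P$, outside the exceptional balls $B_\rho$.}
\end{equation}

Let $\phi_t$ be the flow of $X$, and set $W_T=\phi_{-T}(\{f\leq\rho^2\})$ for $T>0$. This domain is diffeomorphic to $W$, and $X$ points strictly outwards along its boundary. The domains $W_T$ decrease to the union of the stable manifolds of the critical points, each of which has dimension at most $n-1$. Therefore, with respect to $g_0$, the volume of $W_T$ tends to zero as $T\to\infty$, and hence so does the largest distance from a point of $W_T$ to $\partial W_T$.

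We claim that for large $T$, the boundary $\partial W_T$ is strictly mean convex for $g_0$ within each exceptional ball $B_{3\rho}$. A forward trajectory starting in this ball keeps $|x|\leq3\rho$, and so it remains in the interior of $B_{5\rho}$ for as long as $f\leq\rho^2$. It follows that
$$W_T\cap B_{3\rho}=\{|y|\leq h(x)\}\cap B_{3\rho},\qquad h(x)=e^{-nT}\big(\rho^2+e^{-2T}|x|^2\big)^{1/2}.$$
We have $0\leq\Hess h\leq e^{-2T}\rho^{-2}h$, so the Euclidean mean curvature of the boundary is at least $-(n-1)e^{-2T}\rho^{-2}h$. Meanwhile, for large $T$,
$$\partial_\nu f=\frac{2h+2x\cdot\nabla h}{\sqrt{1+|\nabla h|^2}}\geq h.$$
The claim now follows from \eqref{conf}.

Fix a large $T$. To correct the rest of the boundary, we use the collar coordinates $(z,t)\mapsto\phi_t(z)$, where $z\in\partial W_T$ and $t\leq0$. In these coordinates $X=\partial_t$. Let $\xi:\partial W_T\to[0,1]$ be smooth, equal to $0$ in the exceptional balls $B_{2\rho}$, and equal to $1$ outside the exceptional balls $B_{3\rho}$. Since $\partial_\nu t>0$, the claim allows us to choose $N>0$ so that, with respect to $g_0$,
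$$H+(n-1)N\xi\,\partial_\nu t>0\qquad\text{on all of }\partial W_T.$$
Set $\psi=\xi(z)\psi_0(t)$, where $\psi_0$ is smooth and nondecreasing, vanishes for $t\leq-t_0$, and has $\psi_0'(0)=N$. If $t_0$ and $\psi_0(0)$ are small enough, then $0\leq\psi\leq1$, the function $\psi$ vanishes in the exceptional balls $B_{3\rho/2}$, and $\partial W_T$ is strictly mean convex for $e^{2\psi}g_0$. This is our metric. Part (2) holds by construction, and Part (1) holds if $T$ was chosen large enough.

Because $X\psi\geq0$, the new metric still satisfies \eqref{expand}. The support of a minimal hypersurface as in Part (3) must therefore meet an exceptional ball $B_\rho$. As this support avoids $\partial W_T$, the hypersurface is stationary for $g_0$ in the interior of the whole ball $B_{3\rho/2}$. The monotonicity formula then bounds its area from below by a constant $c_0$ that depends only on $g_0$ and $\rho$, and not on $\delta$.
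\end{proof}

Any strictly mean convex boundary of the right topology can be attached to the building block through a thin collar.

\begin{lma}
\label{collar_lem}
Suppose $W$ is a compact Riemannian manifold with a strictly mean convex boundary component that is identified with $\Sp^1\times\Sp^q$. Then there exists $a\geq1$ such that for every $\e\in(0,1)$ there is a metric $N(r)^2dr^2+h_r$ on $[6,7]\times\Sp^1\times\Sp^q$ with the following properties.
\begin{enumerate}
\item
It joins smoothly to $\e^2dr^2+a^2(e^{2b}ds^2+h_{\Sp^q})$ at $r=6$, and to $W$ at $r=7$.
\item
The area element of $h_r$ has strictly negative $r$-derivative everywhere.
\item
We have $\int_6^7N\,dr\leq2\e$, and the volume is at most $C(q)a^{q+1}\e$.
\end{enumerate}
\end{lma}

\begin{proof}
Near the given boundary component, write the metric of $W$ as $dr^2+\hat h_r$, where $r-7\geq0$ is the distance to the boundary. By mean convexity, the area density $\hat\alpha$ of $\hat h_r$ satisfies $\partial_r\hat\alpha<0$ at $r=7$. A metric is determined by its conformal class and its area density, and these can be prescribed independently. We can therefore extend $\hat h_r$ smoothly to $r\in[6,7]$ while keeping $\partial_r\hat\alpha<0$.

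Choose $a\geq 1$ so that $a^{q+1}e^b>\hat\alpha$ throughout the collar. Let $\omega(r)$ be smooth and nondecreasing, equal to $0$ near $r=6$ and to $1$ near $r=7$. Define $h_r$ to be conformal to $(1-\omega)a^2(e^{2b}ds^2+h_{\Sp^q})+\omega\hat h_r$, with area density
$$(1-\omega)a^{q+1}e^b+\omega\hat\alpha.$$
This density is at most $a^{q+1}$ and has negative $r$-derivative. Finally, choose a smooth $N>0$ that equals $\e$ near $r=6$, equals $1$ near $r=7$, and has integral at most $2\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k=0$ and $q=n-2$. Embed the tube $U$ in a coordinate ball of $M$, and let $W$ be the closure of its complement, which is connected. Given $\delta\in(0,1)$, equip $W$ with the metric from Lemma \ref{outer_lem}, and let $a$ be as in Lemma \ref{collar_lem}. Set $\e=\delta a^{-(q+1)}$. Gluing together the building block, the collar and $W$, we obtain a metric $g_\eta$ on $M$ for each small $\eta$, with
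$$\Vol(M,g_\eta)\leq C(n)\delta\qquad\text{and}\qquad\diam(M,g_\eta)\leq2\delta+4\e+11\e\leq17\delta.$$
Outside $U$ the metric does not depend on $\eta$. Thus the hypotheses of Lemma \ref{cross_lem} follow from Part (5) of Lemma \ref{block_lem}, and we fix $\eta$ small enough for its conclusion to hold.

We claim that the support $K$ of any minimal hypersurface satisfies
\begin{equation}
\label{trap}
K\cap\{r=1\}=\emptyset\qquad\Longrightarrow\qquad K\cap\{r\leq7\}=\emptyset.
\end{equation}
Indeed, if $K$ avoids $\{r=1\}$, then both $K\cap\{r<1\}$ and $K\cap\{1<r\leq7\}$ are compact. Suppose the first set is nonempty. It cannot lie within $\{r=0\}$, which has codimension at least two, so $r$ attains a positive maximum on it. The trace of $\Hess r$ along a leaf has the sign of the $r$-derivative of the area density. This is positive for $0<r<1$, contradicting Lemma \ref{max_lem}. If the second set is nonempty, we reach the same contradiction at a maximum of $-r$, because the area density has negative derivative for $1<r\leq7$. This proves \eqref{trap}.

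Every minimal hypersurface is therefore covered either by Lemma \ref{cross_lem} or by Part (3) of Lemma \ref{outer_lem}, and so
$$\A(g_\eta)\geq\min\{c(n),c_0\}.$$
The right-hand side is independent of $\delta$. The theorem follows on letting $\delta\to0$ and scaling all the metrics by one fixed constant.
\end{proof}

\section{The positive scalar curvature case}
\label{psc_sect}

We now take $k=2$, so that the building block has a two-sphere factor of radius $\eta$. Its curvature $\eta^{-2}$ overwhelms the logarithmic losses in Lemma \ref{block_lem}. What remains is to close up the manifold to a sphere without losing positivity of the scalar curvature and without creating new minimal hypersurfaces.

\begin{proof}[Proof of Theorem \ref{main_psc}]
Set $m=n-2\geq3$ and $q=m-2$, and decompose
$$\Sp^m=U\cup(D^2\times\Sp^{m-2}).$$
The second piece consists of a $0$-handle and an $(m-2)$-handle. Let $W$ be obtained from it by removing an open ball from the interior of the $0$-handle. Then $W$ has boundary components $\partial_-W=\Sp^{m-1}$ and $\partial_+W=\partial U$. Choose a smooth function $f$ on $W$ that equals $t^2$ in a collar $[0,t_0]\times\partial_-W$, has $\partial_+W$ as its regular top level set, and has just one interior critical point, nondegenerate and of index $m-2$.

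Choose $\hat g$ and $X$ as in the proof of Lemma \ref{outer_lem}, with $m$ in place of $n$, and ask in addition that $\hat g=dt^2+h_{\Sp^{m-1}}$ and $X=t\partial_t$ in this collar. There we have $\Div_PX\geq0$ and $Xf=2t^2$. The interior critical point is not exceptional. By \eqref{conf}, for large $\lambda$ the metric $e^{2\lambda f}\hat g$ therefore makes $\partial_+W$ strictly mean convex and satisfies
\begin{equation}
\label{expand2}
\Div_PX>0\qquad\text{for all hyperplanes $P$, on }W\setminus\partial_-W.
\end{equation}
Given $\delta\in(0,1)$, we scale this metric so that $W$ has diameter at most $\delta$, which affects neither property. From now on $t$ denotes the distance to $\partial_-W$. It is an odd function of the old coordinate, so near $\partial_-W$ the metric and the vector field have the form
$$dt^2+J(t)^2h_{\Sp^{m-1}}\qquad\text{and}\qquad X=Y(t)\partial_t,$$
where $J$ is even and positive, and $Y$ is odd and positive for $t>0$.

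Let $a$ be given by Lemma \ref{collar_lem}, and set $\e=\delta a^{-(q+1)}$. Glue $W$ through the collar of that lemma to the factor $U$ of the building block. The result is a metric $g_B$ on a closed $m$-ball $B$ with $\partial B=\partial_-W$. On $B\times\Sp^2$, consider
$$g_\eta=g_B+\varphi^2h_{\Sp^2},\qquad\varphi=\eta\,\chi(t/\eta).$$
We have $\varphi=\eta$ outside $\{t<2\eta\}$, so for small $\eta$ this extends the metric \eqref{ansatz}. Because $J$ is even and $\varphi=\eta\sin(t/\eta)$ near $t=0$, collapsing the two-spheres over $\partial B$ gives a smooth metric on
$$(D^m\times\Sp^2)\cup(\Sp^{m-1}\times D^3)=\Sp^n.$$
The volume outside $U\times\Sp^2$ is $O(\eta^2)$. As before, for small $\eta$ the total volume is at most $C(n)\delta$ and the diameter is at most $17\delta$.

Next we estimate the curvature, with constants independent of $\eta$. Where $t\geq2\eta$, the metric is a product. By Lemma \ref{block_lem}, its sectional curvatures are at least $-C|\log\eta|^2$, and
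$$\mathcal{R}(g_\eta)\geq2\eta^{-2}-C|\log\eta|^2.$$
Where $t\leq2\eta$, the metric is doubly warped, and its curvature operator has eigenvalues
$$-\frac{\ddot J}{J},\qquad\frac{1-\dot J^2}{J^2},\qquad-\frac{\dot J\dot\varphi}{J\varphi},\qquad-\frac{\ddot\varphi}{\varphi},\qquad\frac{1-\dot\varphi^2}{\varphi^2}.$$
By \eqref{chi} and the estimate $|\dot J|\leq Ct$, the first three are bounded. The fourth is nonnegative and the last is at least $c_1\eta^{-2}$. Thus the hypotheses of Lemma \ref{cross_lem} hold, and $\min\mathcal{R}(g_\eta)\to\infty$ as $\eta\to0$. Fix $\eta$ so small that the conclusion of that lemma holds and $\mathcal{R}(g_\eta)\geq1/\delta$.

Finally, suppose that the support of a minimal hypersurface $V$ avoids $\{r=1\}$. The proof of \eqref{trap} applies unchanged, and shows that the support lies over $W\setminus\partial_+W$. In this region $X$ lifts to a vector field, which is smooth across $\{t=0\}$ because $Y$ is odd. For $t>0$, the tensor $S=\frac12\mathcal{L}_Xg_\eta$ is the direct sum of the corresponding tensor $S_W$ on $W$ and a two-dimensional block with eigenvalue $X\varphi/\varphi\geq0$.

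The trace of $S$ over a hyperplane is at least the sum of all its eigenvalues except the largest. By \eqref{expand2}, any $m-1$ of the eigenvalues of $S_W$ have positive sum, and by averaging so do all $m$ of them. Hence $\Div_PX>0$ for every hyperplane $P$ wherever $t>0$. The set $\{t=0\}$ has codimension three, and so carries none of the area of $V$. It follows that $\int\Div_PX\,dV>0$, contradicting stationarity.

Every minimal hypersurface therefore meets $\{r=1\}$, and Lemma \ref{cross_lem} gives $\A(g_\eta)\geq c(n)$. Letting $\delta\to0$, scaling by a fixed constant and passing to a subsequence completes the proof.
\end{proof}

\end{document}
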